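\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{obs}[thm]{Observation}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\rk}{rk}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}

\title[The $\gamma$-vectors of flag spheres]{An asymptotic characterization of the $\gamma$-vectors of flag spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $\gamma$-vectors of flag $(d-1)$-spheres are asymptotically the same as the $f$-vectors of flag complexes of dimension less than $\lfloor d/2\rfloor$. We also show that they satisfy the Frankl-F\"uredi-Kalai inequalities up to lower order terms, and the Kruskal-Katona inequalities exactly, apart from at most finitely many pairs of values in each dimension. The proofs rest on an interpretation of each $\gamma_k$ as the normalized dimension of a vector space over a division ring of characteristic two.
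\end{abstract}

\maketitle

\section{Introduction}

Two conjectures guide the study of face numbers of flag spheres, and both concern the \emph{$\gamma$-vector}. The first contains the Charney-Davis conjecture.

\begin{conj}[Gal \cite{Gal}]\label{conj:Gal}
Every flag homology sphere has a nonnegative $\gamma$-vector.
\end{conj}

Known cases include spheres of dimension at most four \cite{DO,Gal} and order complexes \cite{Karu}. See \cite{NZ} for recent lower bounds valid for all flag spheres. The second conjecture adds nonlinear inequalities between consecutive entries, in the manner of the $g$-theorem.

\begin{conj}[Nevo and Petersen \cite{NP}]\label{conj:NP}
The $\gamma$-vector of a flag homology sphere is the $f$-vector of a simplicial complex, and this complex can be chosen to be balanced.
\end{conj}

Nevo and Petersen also raised the possibility that the complex can be chosen to be flag, which is stronger by a theorem of Frohmader \cite{Fro}. Conjecture \ref{conj:NP} was proved for barycentric subdivisions of simplicial spheres by Nevo, Petersen, and Tenner \cite{NPT}. It was later proved for barycentric subdivisions of polytopes \cite{MN} and for edge subdivisions of cross-polytopes \cite{Ais}. For general flag spheres, the nonlinear inequalities we know of compare $\gamma_k$ with $\gamma_1$. Labb\'e and Nevo \cite{LN} showed, among other things, that $\gamma_2\le\binom{\gamma_1}{2}$, and Adamaszek and Hladk\'y \cite{AH} found the largest $\gamma_k$ in odd dimensions when $\gamma_1$ is large. Labb\'e and Nevo also found $f$-vectors of flag complexes that are not $\gamma$-vectors, and they pointed out that there was no conjectural characterization of the $\gamma$-vectors of flag spheres.

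Our main result characterizes them asymptotically, in every dimension. Homology spheres are taken over $\FF_2$ throughout. This includes all triangulated spheres and all integral homology spheres.

\begin{thm}\label{thm:main}
For all $d\ge2$ and $\epsilon>0$ there is a constant $C$ with the following properties.
\begin{enumerate}
\item For every flag homology $(d-1)$-sphere $\Delta$ there is a flag complex $\Gamma$ of dimension less than $\lfloor d/2\rfloor$ such that
\[|\gamma_k(\Delta)-f_k(\Gamma)|\le\epsilon\,\gamma_k(\Delta)+C\quad\text{for all }k.\]
\item For every flag complex $\Gamma$ of dimension less than $\lfloor d/2\rfloor$ there is a flag triangulation $\Delta$ of the $(d-1)$-sphere such that
\[|\gamma_k(\Delta)-f_k(\Gamma)|\le\epsilon\, f_k(\Gamma)+C\quad\text{for all }k.\]
\end{enumerate}
\end{thm}

The error in each entry is measured against that entry alone. This is the main difficulty in (1), since $\gamma_k$ is an alternating sum of face numbers that may all be vastly larger than $\gamma_k$ itself.

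For balanced complexes we obtain a better error term. The Frankl-F\"uredi-Kalai inequalities \cite{FFK} imply that the numbers $(f_k/\binom rk)^{1/k}$ weakly decrease in $k$ for a balanced complex of dimension $r-1$. For $\gamma$-vectors we prove this up to an additive constant.

\begin{thm}\label{thm:bal}
For every $d$ there is a constant $C$ with the following property. Let $\Delta$ be a flag homology $(d-1)$-sphere whose $\gamma$-polynomial has degree $r$. Then $\gamma_1,\dots,\gamma_r$ are positive, and
\[\left(\frac{\gamma_{k+1}}{\binom r{k+1}}\right)^{1/(k+1)}\le\left(\frac{\gamma_k}{\binom rk}\right)^{1/k}+C\qquad(1\le k<r).\]
Moreover, some balanced complex $\Gamma$ of dimension $r-1$ satisfies
$|\gamma_k-f_k(\Gamma)|\le C\gamma_k^{1-1/k}$ for $1\le k\le r$.
\end{thm}

This is enough to give the first assertion of Conjecture \ref{conj:NP} exactly, once the entries are large.

\begin{cor}\label{cor:KK}
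For every $d$ there is a constant $N_0$ such that, if a flag homology $(d-1)$-sphere has $\gamma_k\ge N_0$, then $(\gamma_0,\dots,\gamma_{k+1})$ is the $f$-vector of a simplicial complex. In particular, in each dimension at most finitely many pairs $(\gamma_k,\gamma_{k+1})$ violate the Kruskal-Katona inequalities.
\end{cor}

We do not assume Conjecture \ref{conj:Gal}; nonnegativity is obtained on the way, in Proposition \ref{prp:dim}. We do not prove Conjecture \ref{conj:NP} in its exact form.

The plan is as follows. Section \ref{sec:prelim} fixes notation. Section \ref{sec:good} isolates two properties of $f$-vectors of flag complexes and derives their consequences. Section \ref{sec:hom} proves a vanishing theorem, which we use in Section \ref{sec:gamma} to show that $\gamma$-vectors have the same two properties. In Section \ref{sec:main} we construct the required spheres and prove Theorem \ref{thm:main}. Theorem \ref{thm:bal} and Corollary \ref{cor:KK} are deduced in Section \ref{sec:implications}.

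\section{Preliminaries}\label{sec:prelim}

All simplicial complexes are finite and contain the empty face. A complex $\Delta$ is \emph{flag} if every set of pairwise adjacent vertices is a face. We write $\Delta_k$ for the set of faces with $k$ vertices, and we call these faces \emph{$k$-cliques}. Put $f_k(\Delta)=|\Delta_k|$ and $f(\Delta;x)=\sum_k f_k(\Delta)x^k$. The subcomplex induced on a vertex set $U$ is $\Delta[U]$. A complex is \emph{$r$-colorable} if its graph is, and it is \emph{balanced} if it is $r$-colorable and has dimension $r-1$. The \emph{shadow} $\partial\F$ of a family $\F$ of $k$-sets consists of the $(k-1)$-sets contained in some member of $\F$.

We call $\Delta$ a \emph{homology $(d-1)$-sphere} if, for every face $G$, the link $\lk G$ has the reduced $\FF_2$-homology of a sphere of dimension $d-|G|-1$. Its \emph{$\gamma$-polynomial} $\gamma(\Delta;t)=\sum_i\gamma_it^i$ has integer coefficients, and is defined by expanding the $h$-polynomial as $\sum_i\gamma_it^i(1+t)^{d-2i}$. Equivalently,
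\begin{equation}\label{eq:gamma}
f(\Delta;x)=\sum_{i=0}^{\lfloor d/2\rfloor}\gamma_i\,x^i(1+x)^i(1+2x)^{d-2i}.
\end{equation}
We set $\gamma_i=0$ for $i>d/2$.

Links in a flag homology sphere are induced subcomplexes, and they are again flag homology spheres. Suspension does not change $\gamma$. The \emph{octahedral sphere}, that is, the boundary of the cross-polytope, has $\gamma$-polynomial $1$. Stellar subdivision of an edge $e$ preserves flagness, and it adds $t\gamma(\lk e;t)$ to the $\gamma$-polynomial \cite[Section 2.4]{Gal}.

We will use the \emph{removal lemma} \cite{EFR}: for fixed $b$, a graph with $O(N)$ vertices and $o(N^{b+1})$ cliques of size $b+1$ can be made free of such cliques by deleting $o(N^2)$ edges.

\section{Flag complexes and good vectors}\label{sec:good}

The following definition records all that we will need to know about $\gamma$-vectors.

\begin{defn}\label{def:good}
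Let $c\ge0$. A vector $x=(x_1,\dots,x_r)$ of nonnegative numbers, extended by $x_{r+1}=0$, is \emph{$c$-good} if there is a flag complex $\Delta$ with the following properties.
\begin{enumerate}
\item[(G1)] For $1\le k\le r+1$, every $\F\subseteq\Delta_k$ satisfies $|\F|\le x_k+c|\partial\F|$.
\item[(G2)] For each $1\le k<r$ there is a function $\omega:\Delta_k\cup\Delta_{k+1}\to[0,1]$ such that $\omega(F)\le\omega(G)$ whenever $G\subset F$, and
\[\sum_{G\in\Delta_k}\omega(G)\le x_k,\qquad\sum_{F\in\Delta_{k+1}}\omega(F)\ge x_{k+1}-cx_k.\]
\end{enumerate}
\end{defn}

\begin{obs}\label{obs:good}
If $\Gamma$ is a flag complex of dimension less than $r$, then $(f_1(\Gamma),\dots,f_r(\Gamma))$ is $0$-good. If $x$ is $c$-good and $x_k=0$, then (G2) gives $x_{k+1}=0$. Thus the zeros of $x$ are at the end, and deleting them leaves a $c$-good vector.
\end{obs}

For $\rho>0$, call a nonempty family $\F$ of $j$-sets \emph{$\rho$-thick} if each member of $\partial\F$ lies in more than $\rho$ members of $\F$.

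\begin{lem}\label{lem:thick}
Let $x$ and $\Delta$ be as in Definition \ref{def:good}, let $1\le k\le r$, and let $\F\subseteq\Delta_{k+1}$ be $\rho$-thick. Then $(1-ck/\rho)|\partial\F|\le x_k$, and $\F$ covers at most $k!\,|\partial\F|/\rho^{k-1}$ vertices.
\end{lem}

\begin{proof}
Let $T\subset G\in\partial\F$ with $|T|=k-1$. Whenever $G\cup\{v\}\in\F$ we have $T\cup\{v\}\in\partial\F$. Hence $\partial\F$ is $\rho$-thick, and double counting gives $\rho|\partial\partial\F|\le k|\partial\F|$. The first claim now follows from (G1) applied to $\partial\F$. The second follows by iterating the double count.
\end{proof}

The next lemma is a weighted form of Tur\'an's theorem. Its proof is the symmetrization argument of Motzkin and Straus, as used by Bollob\'as \cite{Bol}. For a probability distribution $p$ on the vertices of a flag complex, let $\kappa_j(p)$ be the probability that $j$ independent samples form a $j$-clique.

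\begin{lem}\label{lem:turan}
For all $s\ge1$ we have $\kappa_2(p)\le1-1/s+e^{s+1}\kappa_{s+1}(p)$.
\end{lem}

\begin{proof}
Among the maximizers of $\Phi=\kappa_2-e^{s+1}\kappa_{s+1}$, take one with smallest support. Choose two vertices $u,v$ of the support, and vary $p(u)$ and $p(v)$ while keeping their sum fixed. If $u$ and $v$ were not adjacent, $\Phi$ would vary affinely and we could shrink the support. So the support is a clique, and $\Phi$ varies as $A+Bp(u)p(v)$. Minimality forces $B>0$, and hence $p(u)=p(v)$.

Thus $p$ is uniform on a $q$-clique. If $q\le s$, then $\Phi\le1-1/s$. If $q>s$, then $\kappa_{s+1}\ge(s+1)!/(s+1)^{s+1}\ge e^{-s-1}$, so $\Phi\le0$.
\end{proof}

For $f$-vectors of flag complexes, the following holds with no error term, by a theorem of Fisher and Ryan \cite{FR}. Our use of entropy follows an idea of Chao and Yu \cite{CY}.

\begin{prp}\label{prp:means}
Let $(x_1,\dots,x_r)$ be $c$-good with positive entries, and put $\lambda_k=(x_k/\binom rk)^{1/k}$. Then $\lambda_{k+1}\le\lambda_k+C$ for $1\le k<r$, where $C$ depends only on $r$ and $c$.
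\end{prp}

\begin{proof}
Implied constants depend only on $r$ and $c$. Put
\[\rho=\frac{x_{k+1}}{x_k}-c,\qquad\lambda=\frac{k+1}{r-k}\,\rho.\]
Then $\lambda_{k+1}^{k+1}=\lambda_k^k(\lambda+O(1))$, so it suffices to show that $\lambda\le\lambda_k+O(1)$. We may assume that $\rho$ is large.

Take $\omega$ as in (G2). Then
\[\int_0^1\Big(|\{F\in\Delta_{k+1}:\omega(F)>\theta\}|-\rho\,|\{G\in\Delta_k:\omega(G)>\theta\}|\Big)\,d\theta\ge0.\]
The first set is nonempty for small $\theta$, and the integrand is nonpositive when that set is empty. So some nonempty $\F\subseteq\Delta_{k+1}$ has $|\F|\ge\rho|\partial\F|$. Choose a smallest such family. It is $\rho$-thick, because deleting all members through a $k$-set lying in at most $\rho$ of them would leave a smaller one. By Lemma \ref{lem:thick}, it now suffices to prove
\begin{equation}\label{eq:shadow}
|\partial\F|\ge(1-O(1/\rho))\binom rk\lambda^k.
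\end{equation}
We may assume that $|\partial\F|\le\binom rk\lambda^k$. Then $\F$ covers $O(\rho)$ vertices, by Lemma \ref{lem:thick}. By (G1), these vertices span $O(\rho^r)$ cliques of size $r+1$.

Let $(X_1,\dots,X_{k+1})$ be a uniformly random ordering of a uniformly random member of $\F$. Writing $H$ for entropy, put
$y_i=\exp H(X_i\mid X_1,\dots,X_{i-1})$. Then $y_1\cdots y_{k+1}=(k+1)!\,|\F|$, and
\begin{equation}\label{eq:y}
y_1\cdots y_k\le k!\,|\partial\F|,\qquad y_{k+1}\ge(k+1)\rho=(r-k)\lambda.
\end{equation}

Fix $1\le i\le k$, and put $T=(X_1,\dots,X_{i-1})$ and $s=r-i+1$. Given $T$, the variables $X_i,\dots,X_{k+1}$ have a common law $p_T$. All values of $p_T$ are at most $1/\rho$, since this is true of the law of $X_{k+1}$ given $X_1,\dots,X_k$. Because $\Delta$ is flag, $T$ together with any $(s+1)$-clique in the support of $p_T$ forms an $(r+1)$-clique. Therefore
\[\mathbb E\,\kappa_{s+1}(p_T)=O(\rho^r)\cdot\rho^{-(i-1)}\rho^{-(s+1)}=O(1/\rho).\]
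Let $q_T$ be the law of $(X_i,X_{i+1})$ given $T$. It is supported on edges, so Jensen's inequality gives
\[\log\frac{y_{i+1}}{y_i}=\mathbb E\log\frac{p_T(X_i)\,p_T(X_{i+1})}{q_T(X_i,X_{i+1})}\le\log\mathbb E\,\kappa_2(p_T).\]
By Lemma \ref{lem:turan}, we get $y_{i+1}/y_i\le(r-i)/(r-i+1)+O(1/\rho)$. It follows that
\[\frac{y_{k+1}}{r-k}\le(1+O(1/\rho))\,\frac{y_i}{r-i+1}\qquad(1\le i\le k).\]
Multiplying these $k$ inequalities and using \eqref{eq:y} yields \eqref{eq:shadow}.
\end{proof}

Next we approximate a run of entries of a good vector that have a common scale. In the following lemma everything depends on a suppressed index tending to infinity, except for $r,c,a,b$, and $\eta$.

\begin{lem}\label{lem:scale}
Let $(x_1,\dots,x_r)$ be $c$-good, let $1\le a\le b\le r$, and let $N\to\infty$. Suppose that $x_k=O(N^k)$ for $a\le k\le b$, and that $x_{b+1}=o(N^{b+1})$. Then for every $\eta>0$ there are flag complexes $\Gamma$, with $O(N)$ vertices and no $(b+1)$-cliques, such that eventually
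\[|f_k(\Gamma)-x_k|\le\eta N^k\qquad(a\le k\le b).\]
\end{lem}

\begin{proof}
Let $\Delta$ be as in Definition \ref{def:good}, and let $\rho=\delta N$ for a small constant $\delta>0$. For each $a\le k<b$, start with the family $\Delta_{k+1}$. As long as some $k$-clique lies in at least one and at most $\rho$ remaining members, delete those members. Each $k$-clique is used at most once, so the deleted members have total $\omega$-weight at most $\rho x_k$. Hence at least $x_{k+1}-(c+\rho)x_k$ members remain. The remaining family is empty or $\rho$-thick, so it covers $O(N)$ vertices by Lemma \ref{lem:thick}.

Let $W$ be the set of vertices covered by these $b-a$ families. If $\delta$ is small enough, then eventually
\[f_k(\Delta[W])\ge x_k-\tfrac12\eta N^k\qquad(a<k\le b).\]
On the other hand, (G1) gives $f_k(\Delta[W])\le x_k+O(N^{k-1})$ for $1\le k\le b+1$. By the removal lemma, we can destroy all $(b+1)$-cliques of $\Delta[W]$ by deleting $o(N^2)$ edges. This changes each $f_k$ by $o(N^k)$.

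The resulting flag complex $\Gamma'$ has the required $f_k$ for $a<k\le b$, and $f_a(\Gamma')\le x_a+o(N^a)$. If $f_a(\Gamma')<x_a$, add a disjoint copy of the clique complex of the complete $a$-partite graph with parts of size $\lfloor(x_a-f_a(\Gamma'))^{1/a}\rfloor$.
\end{proof}

\section{Homology over a division ring}\label{sec:hom}

In this section and the next, $\Delta$ is a flag homology $(d-1)$-sphere on a set $V$ of $n$ vertices, and $\FF$ is an infinite field of characteristic two. Unmarked tensor products are over $\FF$.

We attach to $\Delta$ an analogue of the $\ell^2$-chain complex studied by Davis and Okun \cite{DO}, and we prove that its homology lies in the middle degree. This is the behavior predicted by the Singer conjecture. For the role of the prime two in that conjecture, see the work of Avramidi, Okun, and Schreve \cite{AOS1,AOS2}.

\subsection{The division ring}

For $U\subseteq V$, let $R_U$ be the group algebra over $\FF$ of the right-angled Artin group
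\[\langle\, t_v\ (v\in U)\ :\ t_ut_v=t_vt_u\text{ for }\{u,v\}\in\Delta\,\rangle.\]
Such groups are residually torsion-free nilpotent \cite{DK}. By a theorem of Jaikin-Zapirain \cite[Corollary 1.3]{JZ}, the ring $R_V$ therefore has a \emph{universal division ring of fractions} $D$. This means that $D$ contains $R_V$, is generated by it as a division ring, and satisfies
\begin{equation}\label{eq:univ}
\rk_{D'}\phi(A)\le\rk_DA
\end{equation}
for every matrix $A$ over $R_V$ and every homomorphism $\phi$ from $R_V$ to a division ring $D'$.

Let $D_U\subseteq D$ be the division ring generated by $R_U$. Since $R_U$ is a retract of $R_V$, the inequality \eqref{eq:univ} also holds for $R_U\subseteq D_U$. We use two further facts, due to Cohn \cite[Chapters 4 and 5]{Cohn}.
\begin{enumerate}
\item[(C1)] A homomorphism from $R_U$ to a division ring that preserves the ranks of all matrices extends to $D_U$.
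\item[(C2)] Let $D_0\subseteq D_1$ be division rings. The ring obtained from $D_1$ by freely adjoining an element $s$ that commutes with $D_0$ embeds in a division ring. In it, $D_1sD_1\cong D_1\otimes_{D_0}D_1$.
\end{enumerate}

Let $*$ be the $\FF$-linear anti-automorphism of $R_V$ that fixes each $t_v$. Apply \eqref{eq:univ} to $*$, viewed as a homomorphism to $D^{\mathrm{op}}$. It shows that the $*$-transpose does not increase rank. Being an involution, the $*$-transpose preserves rank. So by (C1), $*$ extends to an anti-automorphism of $D$.

The proof of the next lemma extends the Fox derivative to $D_U$.

\begin{lem}\label{lem:fox}
Let $v\in U$, let $U'=U\setminus\{v\}$, and let $U''$ be the set of neighbors of $v$ in $U$. Then the map
\[z_v:D\otimes_{D_{U''}}D\to D\otimes_{D_{U'}}D,\qquad a\otimes b\mapsto at_v\otimes b+a\otimes t_vb,\]
is injective.
\end{lem}

\begin{proof}
The functor $D\otimes_{D_U}(-)\otimes_{D_U}D$ is exact, so we may replace $D$ by $D_U$. Let $D'$ be a division ring given by (C2) for $D_{U''}\subseteq D_U$, and let $\varepsilon$ be a central variable. Define $\phi:R_U\to D'((\varepsilon))$ by $t_v\mapsto t_v+\varepsilon s$, fixing $\FF$ and the other generators.

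Modulo $\varepsilon$, the map $\phi$ is the inclusion. So it takes matrices that are invertible over $D_U$ to invertible matrices, and it does not decrease ranks. By \eqref{eq:univ} and (C1), it extends to $D_U$. The elements $a$ such that
\[\phi(a)\in a+\varepsilon D_UsD_U+\varepsilon^2D'[[\varepsilon]]\]
form a division ring containing $R_U$, so they are all of $D_U$. Taking the coefficient of $\varepsilon$ therefore gives a derivation $\delta:D_U\to D_U\otimes_{D_{U''}}D_U$ with $\delta(D_{U'})=0$ and $\delta(t_v)=1\otimes1$. The map $a\otimes b\mapsto a\delta(b)$ is well defined on $D_U\otimes_{D_{U'}}D_U$, and it is a left inverse of $z_v$.
\end{proof}

\subsection{Coefficient systems}

A \emph{system} $\M$ on a complex $K$ consists of $\FF$-vector spaces $\M(F)$ for $F\in K$, and compatible linear maps $\M(F)\to\M(G)$ for $G\subseteq F$. Its chain complex has $\bigoplus_{|F|=i}\M(F)$ in degree $i$, and the differential is the sum of the maps that delete one vertex. We write $H_i(K;\M)$ for the homology. Tensor products of systems are taken face by face.

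Let $X$ be a vector space. Suppose each $v\in V$ is given a list $\phi_v=(\phi_{v,1},\dots,\phi_{v,b_v})$ of linear operators on $X$, and that operators at adjacent vertices commute. These data define a system on each $\Delta[U]$, namely
\[F\mapsto\Big(\bigotimes_{u\in U\setminus F}\FF^{b_u}\Big)\otimes X.\]
Here deleting $v$ acts by $\sum_ie_i\otimes\phi_{v,i}$, where $(e_i)$ is the standard basis of the new factor $\FF^{b_v}$. Let $\M_U$ be the system obtained from $X=D$ and $\phi_v=(1,t_v)$, acting by left multiplication. It consists of right $D$-vector spaces and injective $D$-linear maps.

\begin{lem}\label{lem:square}
For all $U\subseteq V$ and $i>0$, we have $H_i(\Delta[U];\M_U\otimes\M_U)=0$.
\end{lem}

\begin{proof}
Let $X=D\otimes D$. Say that a choice of lists is \emph{acyclic} if, for every $U$, the resulting chain complex $C(U)$ has no homology in positive degrees.

First take the one-term lists $(z_v)$, where $z_v$ is given on $X$ by the formula of Lemma \ref{lem:fox}. Then $H_0(C(U))=D\otimes_{D_U}D$, because the elements of $D$ that can be moved across the tensor sign in this quotient form a division ring. Since $\Delta$ is flag, $C(U)/C(U')$ is $C(U'')$ shifted by one degree. The connecting map $H_0(C(U''))\to H_0(C(U'))$ is the injection of Lemma \ref{lem:fox}. By induction on $|U|$, these lists are acyclic.

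Next, appending an operator to one list $\phi_v$ preserves acyclicity. Indeed, if $v\in U$, then forgetting the new coordinate maps the new complex onto the old complex $C(U)$, with kernel $C(U\setminus\{v\})$.

Finally, $\M_U\otimes\M_U$ comes from the lists $(1\otimes1,\,t_v\otimes1,\,1\otimes t_v,\,t_v\otimes t_v)$. After we apply $*$ to the first factor of $X$, the sum of the two middle operators is $z_v$. So up to a change of basis in $\FF^4$, these lists are obtained from $(z_v)$ by appending operators.
\end{proof}

We pass from the tensor square to the system itself by the classical squaring argument of Smith and Steenrod.

\begin{lem}\label{lem:smith}
Let $\M$ be a system on a homology $(m-1)$-sphere $K$. If $H_i(K;\M\otimes\M)=0$ for all $i>0$, then $H_i(K;\M)=0$ for all $i>m/2$.
\end{lem}

\begin{proof}
Call a system \emph{elementary} if it has the form $\I(F)=\bigoplus_{G\subseteq F}X_G$, with projections as its maps. Its chain complex is a sum of chain complexes of links. So its only homology is $H_m(K;\I)=\bigoplus_{G\in K}X_G$, where $x\in X_G$ corresponds to the cycle with value $x$ on each facet containing $G$.

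Every system $\M$ embeds in an elementary one, with $X_G=\M(G)$. Hence there is a resolution $0\to\M\to\I^0\to\I^1\to\cdots$ by elementary systems. Tensor products of elementary systems are elementary, so $\I^\bullet\otimes\I^\bullet$ is a resolution of $\M\otimes\M$ of the same kind. Consider the cochain complexes
\[P=H_m(K;\I^\bullet),\qquad J=H_m(K;\I^\bullet\otimes\I^\bullet).\]
We have $H^j(P)=H_{m-j}(K;\M)$, and $H^j(J)=0$ for $j<m$ by hypothesis.

Multiplying cycles facet by facet gives a surjective chain map $P\otimes P\to J$, which commutes with the interchange $\tau$ of the two factors. Write $P^p=\bigoplus_GX^p_G$. The kernel $Q$ of our map is the sum of the spaces $X^p_G\otimes X^{p'}_{G'}$ with $G\cup G'\notin K$. These are permuted freely by $\tau$. So $\pi=1+\tau$ satisfies $\ker(\pi|_Q)=\pi Q$. Let $\delta$ denote the differential, and put $\nabla=\delta+\pi$. Then $\nabla^2=0$.

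Suppose that $2j<m$, and that $\alpha\in P^j$ is a cocycle but not a coboundary. In $J$ we can solve successively
\[\alpha\otimes\alpha=\delta b_1,\qquad\pi b_1=\delta b_2,\qquad\pi b_2=\delta b_3,\qquad\dots,\]
with $b_i$ of degree $2j-i$. Lifting $\sum_ib_i$ to an element $b$ of $P\otimes P$, we get $\alpha\otimes\alpha=\nabla b+q$, where $q\in Q$ and $\nabla q=0$. The lowest-degree component of $q$ is killed by $\pi$, so it equals $\pi q'$ for some homogeneous $q'\in Q$. Replacing $(b,q)$ by $(b+q',q+\nabla q')$ removes this component. Repeating this step, we may assume that $q$ has no component in degree $2j$.

Choose a linear form $\ell$ on $P$, supported in degree $j$, that vanishes on coboundaries and has $\ell(\alpha)=1$. Then $\ell\otimes\ell$ vanishes on $\nabla b$ and on $q$, but not on $\alpha\otimes\alpha$. This is a contradiction.
\end{proof}

Identify each $\M_U(F)$ with its image $L_F$ in $M=\M_U(\emptyset)$. Thus $M$ consists of the arrays $(y_\beta)$ of elements of $D$, indexed by $\beta\in\{0,1\}^U$, and $L_v$ is the graph of $t_v$ in the direction $v$.

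\begin{obs}\label{obs:L}
For a face $F$, the space $L_F=\bigcap_{v\in F}L_v$ has dimension $2^{|U|-|F|}$ over $D$. The chain complex $\bigoplus_{G\subseteq F}L_G$ has homology only in degree zero, equal to $M/\sum_{v\in F}L_v$. If $u\ne v$ are not adjacent, then $L_u\cap L_v=0$.
\end{obs}

Indeed, let $\left(\begin{smallmatrix}1&0\\t_v&1\end{smallmatrix}\right)$ act in the direction $v$. For $v\in F$ these automorphisms commute, and their product takes all the $L_G$ with $G\subseteq F$ to the corresponding coordinate subspaces. This gives the first two claims. The last holds because $t_ut_v-t_vt_u$ is nonzero, and hence invertible.

\begin{prp}\label{prp:middle}
If $K=\Delta[U]$ is a homology $(m-1)$-sphere, then $H_i(K;\M_U)=0$ unless $i=m/2$.
\end{prp}

\begin{proof}
By Lemmas \ref{lem:square} and \ref{lem:smith}, it suffices to show that $H_i$ and $H_{m-i}$ have the same dimension over $D$. Consider the double complex $\bigoplus_{G\subseteq F\in K}L_G$, whose differentials delete a vertex from $G$ and add a vertex to $F$. For fixed $G$, the homology is one copy of $L_G$, located at $|F|=m$ and given by summing over the facets. For fixed $F$, the homology is described in Observation \ref{obs:L}. Hence $H_i(K;\M_U)$ is the cohomology in degree $m-i$ of the cochain complex
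\begin{equation}\label{eq:cochain}
\bigoplus_{F\in K}\Big(M\Big/\sum_{v\in F}L_v\Big).
\end{equation}

Let $\bar\beta$ be the complement of $\beta\in\{0,1\}^U$. The sesquilinear form $\sum_\beta y_\beta^*y'_{\bar\beta}$ on $M$ is nondegenerate. It vanishes on each $L_v$, since $t_v^*=t_v$ and the characteristic is two. So $L_v^\perp=L_v$, and $L_F$ is paired perfectly with $M/\sum_{v\in F}L_v$. Thus \eqref{eq:cochain} is dual to the chain complex of $\M_U$, and the claim follows.
\end{proof}

\section{The $\gamma$-vector is good}\label{sec:gamma}

From now on $M$ and $L_F$ refer to $U=V$, and dimensions are taken over $D$. For a word $w$ in the alphabet $V$, let $L_w$ be the intersection of the spaces $L_v$ over the letters $v$ of $w$. This is $L_F$ if the letters form a face $F$, and it is zero otherwise.

Choose distinct scalars $a_v\in\FF$ for $v\in V$. For integers $m_1,\dots,m_k\ge0$, let $E(m_1,\dots,m_k)$ be the space of functions $g:V^k\to M$ such that $g(w)\in L_w$ for all $w$, and
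\begin{equation}\label{eq:moments}
\sum_{v\in V}a_v^j\,g(w_1,\dots,w_{i-1},v,w_{i+1},\dots,w_k)=0
\end{equation}
for all $w$, all $i$, and all $0\le j<m_i$. For $1\le k\le\lfloor d/2\rfloor+1$, put
\[E_k=E(d,\,d-2,\,\dots,\,d-2k+2).\]
This choice is modeled on the pairing of free resolutions with supernatural bundles due to Eisenbud and Schreyer \cite{ES}, although we use none of their results.

\begin{prp}\label{prp:dim}
We have $\dim E_k=2^{n-k}\,k!\,\gamma_k(\Delta)$. In particular, $\gamma_k(\Delta)\ge0$.
\end{prp}

\begin{proof}
Put $m_i=d-2i+2$. For $S\subseteq V$, let
\[\K(S)=\bigotimes_{i=1}^k\big[\FF^S\to\FF^{m_i}\big].\]
Here the $i$th factor lies in degrees $1$ and $0$, and it sends $v$ to $(1,a_v,\dots,a_v^{m_i-1})$. The complex $\K(S)$ has one summand $\K_w=\bigotimes_{i\notin I}\FF^{m_i}$, in degree $|I|$, for each partial word $w:I\to S$ with $I\subseteq\{1,\dots,k\}$. Let
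\[B=\bigoplus_wL_w\otimes\K_w\ \subseteq\ M\otimes\K(V).\]
This subcomplex lies in degrees $0,\dots,k$, and $H_k(B)=E_k$. We first show that it has no other homology.

Consider
\[T=\bigoplus_{G\subseteq F\in\Delta}L_F\otimes\K(G),\]
with the degrees of $\K(G)$ raised by $|F\setminus G|$. Its differential is the sum of three commuting differentials. The first is that of $\K(G)$, the second deletes a vertex of $F\setminus G$ from $F$, and the third adds a vertex of $F\setminus G$ to $G$.

Map $T$ to $B$ by inclusion on the summands with $G=F$, and by zero on the others. This is a chain map, since the two contributions of a summand with $|F\setminus G|=1$ cancel. To see that it is a quasi-isomorphism, filter both complexes by the degree in $\K$. A partial word $w$ whose set of letters is a face $S$ contributes $\bigoplus_{S\subseteq G\subseteq F}L_F\otimes\K_w$ to the associated graded complex of $T$. For fixed $F\ne S$, this is acyclic under the third differential. So its homology is $L_S\otimes\K_w$, which maps identically to the corresponding summand of $B$.

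Now filter $T$ by $|G|$ instead. The piece belonging to $G$ is the tensor product of $\K(G)$ with the chain complex of the system $F'\mapsto L_{G\cup F'}$ on $\lk G$. If $\lk G=\Delta[U]$, this system is a sum of copies of $\M_U$. By Proposition \ref{prp:middle}, its homology vanishes unless $|G|=d-2j$ for some $j$, and then it lies in degree $j$. If $j<k$, then $|G|=m_{j+1}$. In that case the $(j+1)$st factor of $\K(G)$ is given by a square Vandermonde matrix, so $\K(G)$ is acyclic. It follows that $T$, and hence $B$, has no homology in degrees below $k$.

It remains to compute the Euler characteristic. The same filtration gives
\[(-1)^k\dim E_k=\sum_j\ \sum_{|G|=d-2j}2^{n-|G|}f(\lk G;-\tfrac12)\cdot2^kj(j-1)\cdots(j-k+1).\]
On the other hand, $f(\Delta;x)=\sum_G(x+\frac12)^{|G|}f(\lk G;-\frac12)$, and the terms with $d-|G|$ odd vanish. Divide this by $(1+2x)^d$, put $u=(1+2x)^{-2}$, and use \eqref{eq:gamma}. We obtain
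\[\gamma\Big(\Delta;\frac{1-u}4\Big)=\sum_j\ \sum_{|G|=d-2j}2^{-|G|}f(\lk G;-\tfrac12)\,u^j.\]
Differentiating $k$ times at $u=1$ gives $(-1)^k\dim E_k=2^{n+k}(-\frac14)^kk!\,\gamma_k$.
\end{proof}

The spaces $E_k$ for different $k$ are related by fixing one letter of a word. This is the source of the nonlinear inequalities.

\begin{prp}\label{prp:good}
The vector $(\gamma_1(\Delta),\dots,\gamma_{\lfloor d/2\rfloor}(\Delta))$ is $3d$-good.
\end{prp}

\begin{proof}
We verify Definition \ref{def:good} with the complex $\Delta$ itself. Write $u_k=2^{n-k}k!$, so that $\dim E_k=u_k\gamma_k$ and $u_{k+1}=(k+1)u_k/2$.

For (G1), let $\F\subseteq\Delta_k$. Consider the functions with $g(w)\in L_w$ that are supported on orderings of members of $\F$. They form a space of dimension $u_k|\F|$. For such a function, the sum in \eqref{eq:moments} is zero unless the $k-1$ fixed letters form a member $G$ of $\partial\F$, and then it lies in $L_G$. So \eqref{eq:moments} imposes at most $kd\,u_{k-1}|\partial\F|=2d\,u_k|\partial\F|$ conditions. Hence $\gamma_k\ge|\F|-2d|\partial\F|$.

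For (G2), let $1\le k<\lfloor d/2\rfloor$. Let $X\subseteq E_{k+1}$ and $Y\subseteq E_k$ be the spaces $E(d,\dots,d)$ on words of length $k+1$ and $k$, respectively.

\smallskip\noindent\textbf{Step 1 ($X$ is large).}
Pass from $E_{k+1}$ to $X$ by raising $m_{k+1}$ to $d$, then $m_k$, and so on, one unit at a time. This takes $k(k+1)$ steps. At each step, the other $k$ parameters are entrywise at least $(d,d-2,\dots,d-2k+2)$. So the new condition \eqref{eq:moments} is the vanishing of a linear map with values in $E_k$. Therefore
\[\dim X\ge u_{k+1}\gamma_{k+1}-k(k+1)u_k\gamma_k.\]

\smallskip\noindent\textbf{Step 2 (leading terms).}
Order the words of each length lexicographically. Let $X_w\subseteq L_w$ be the space of values $g(w)$, taken over all $g\in X$ that vanish on every word greater than $w$. Define $Y_w$ in the same way. Then $\sum_w\dim X_w=\dim X$ and $\sum_w\dim Y_w=\dim Y\le u_k\gamma_k$.

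Let $w^{(i)}$ be the word $w$ with its $i$th letter deleted. Fixing the $i$th letter takes $X$ into $Y$ and respects the order of words. So
\begin{equation}\label{eq:lead}
X_w\subseteq Y_{w^{(i)}}\cap L_{w_i}.
\end{equation}
Given positions $i\ne j$, a word with $w_i=w_j$ is determined by $w^{(i)}$. By \eqref{eq:lead}, the words with a repeated letter thus contribute at most $\binom{k+1}2\dim Y$ to $\dim X$.

\smallskip\noindent\textbf{Step 3 (a factor of two).}
Fix a word $w'$ of length $k$, and consider the vertices $v$ with
\[\dim(Y_{w'}\cap L_v)>\tfrac12\dim Y_{w'}.\]
By Observation \ref{obs:L} they are pairwise adjacent, so there are at most $d$ of them. For $w\in V^{k+1}$, put
\[\xi(w)=\min\Big\{\dim X_w,\ \tfrac12\dim Y_{w^{(1)}},\ \dots,\ \tfrac12\dim Y_{w^{(k+1)}}\Big\}.\]
Together with \eqref{eq:lead}, the last remark gives
\[\sum_w(\dim X_w-\xi(w))\le\tfrac12(k+1)d\dim Y.\]

\smallskip\noindent\textbf{Step 4 (the weights).}
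For $F\in\Delta_{k+1}$ and $G\in\Delta_k$, define
\[\omega(F)=\frac1{u_{k+1}}\sum_{w\text{ ordering }F}\xi(w),\qquad
\omega(G)=\frac1{u_k}\sum_{w'\text{ ordering }G}\dim Y_{w'}.\]
These numbers lie in $[0,1]$, and $\sum_G\omega(G)\le\gamma_k$. If $G\subset F$, then each ordering of $G$ is induced by exactly $k+1$ orderings of $F$, so $\omega(F)\le\omega(G)$. Finally, Steps 1--3 give
\[\sum_F\omega(F)\ge\gamma_{k+1}-(2k+k+d)\gamma_k\ge\gamma_{k+1}-3d\,\gamma_k.\qedhere\]
\end{proof}

\section{Spheres with prescribed $\gamma$-vectors}\label{sec:main}

Call a flag PL sphere \emph{gluable} if it has two nonadjacent vertices whose links are octahedral spheres.

\begin{lem}\label{lem:glue}
If $\Delta$ and $\Delta'$ are gluable $(d-1)$-spheres, then some gluable $(d-1)$-sphere has $\gamma$-polynomial $\gamma(\Delta;t)+\gamma(\Delta';t)-1$.
\end{lem}

\begin{proof}
Delete one of the two special vertices from each sphere, and identify their links. The result is a PL sphere, and it is flag because the links are induced. The other two special vertices keep their links and are not adjacent. The $f$-polynomial is $f(\Delta;x)+f(\Delta';x)-(1+2x)^d$, so \eqref{eq:gamma} gives the claim.
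\end{proof}

\begin{lem}\label{lem:blowup}
Let $2\le2b\le d$, and let $\Lambda$ be a flag complex on $\{1,\dots,p\}$ with no $(b+1)$-cliques, where $p\ge1$. For every integer $m\ge0$ there is a gluable $(d-1)$-sphere with $\gamma_k=0$ for $k>b$ and
\[\gamma_k=f_k(\Lambda)m^k+O((m+1)^{k-1})\qquad(1\le k\le b).\]
The implied constant depends only on $\Lambda$ and $b$.
\end{lem}

\begin{proof}
Suspensions of gluable spheres are gluable, so we may assume that $d=2b$. Start with the boundary of the cyclic $2b$-polytope on $2p+2b$ vertices, and put $e_i=\{2i-1,2i\}$. By Gale's evenness condition, any union of $b$ of these pairs is a facet. Hence the sets $e_S=\bigcup_{i\in S}e_i$, for $S\in\Lambda$, generate a subcomplex $A$. It is flag because $\Lambda$ is.

Take the barycentric subdivision relative to $A$. A face of this subdivision consists of a face $\sigma\in A$ together with a chain of faces that contain $\sigma$ and are not in $A$. So the subdivision is flag, and $A$ is an induced subcomplex of it. It also has a facet $\{v_1,\dots,v_d\}$ disjoint from $A$, lying inside $e_{p+1}\cup\dots\cup e_{p+b}$.

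Put $v'_1=v_1$. For $j=2,\dots,d-1$ in turn, subdivide the edge $\{v'_{j-1},v_j\}$ by a new vertex $v'_j$. When it is created, $v'_j$ has as its link the $(j-1)$-fold suspension of the original link of $\{v_1,\dots,v_j\}$. Therefore the edge $\{v'_{d-1},v_d\}$ has an octahedral link. Subdivide this edge into a path with three interior vertices. The first and third are not adjacent, and their links are octahedral and disjoint from $A$. Call the resulting gluable sphere $\Sigma$. It still contains $A$ as an induced subcomplex.

Now subdivide each of $e_1,\dots,e_p$ into a path with $m$ interior vertices. The sphere remains gluable. Each subdivision of an edge $e$ adds $t\gamma(\lk e;t)$, and the two halves of $e$ have the same link as $e$. Since the $e_i$ are disjoint, induction on their number shows that the final $\gamma$-polynomial is
\[\sum_{S\in\Lambda}(mt)^{|S|}\,\gamma(\lk_\Sigma e_S;t).\]
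Each polynomial $\gamma(\lk_\Sigma e_S;t)$ is independent of $m$, has constant term $1$, and has degree at most $b-|S|$.
\end{proof}

\begin{cor}\label{cor:scale}
Under the hypotheses of Lemma \ref{lem:scale}, and for $d\ge2b$, there are gluable $(d-1)$-spheres such that $\gamma_k=O(N^k)$ for all $k$, $\gamma_k=0$ for $k>b$, and eventually $|\gamma_k-x_k|\le3\eta N^k$ for $a\le k\le b$.
\end{cor}

\begin{proof}
Let $\Gamma$ be given by Lemma \ref{lem:scale}, with $n=O(N)$ vertices. Adding an isolated vertex if necessary, assume $n\ge1$. Sample $p$ vertices of $\Gamma$ uniformly and independently. Let $\Lambda$ be the flag complex on $\{1,\dots,p\}$ in which two indices are adjacent when their samples are. It has no $(b+1)$-cliques.

The random variable $f_k(\Lambda)/p^k$ has mean $f_k(\Gamma)/n^k+O(1/p)$ and variance $O(1/p)$, uniformly in $\Gamma$. So for a large constant $p$, some outcome satisfies
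\[|f_k(\Lambda)(n/p)^k-f_k(\Gamma)|\le\eta N^k\qquad(1\le k\le b).\]
Apply Lemma \ref{lem:blowup} with $m=\lfloor n/p\rfloor$. There are only finitely many possible $\Lambda$, so the remaining error in $\gamma_k$ is $O(N^{k-1})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Put $r=\lfloor d/2\rfloor$, and suppose that (1) or (2) fails for some $\epsilon$. Then there is a sequence of counterexamples for $C=1,2,3,\dots$. Let $x=(x_1,\dots,x_r)$ be the $\gamma$-vector of the counterexample in case (1), and its $f$-vector in case (2). These vectors are $3d$-good, by Proposition \ref{prp:good} and Observation \ref{obs:good}.

Put $\ell_k=x_k^{1/k}$. Observation \ref{obs:good} and Proposition \ref{prp:means} give $\ell_{k+1}=O(\ell_k+1)$. So after passing to a subsequence, there is a $q\ge0$ such that $x_k\to\infty$ for $k\le q$, while $x_k$ is bounded for $k>q$. We may also assume that $\ell_{k+1}/\ell_k$ has a finite limit for each $k<q$.

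Divide $\{1,\dots,q\}$ into intervals by cutting after each $k$ for which this limit is zero. Assign to an interval $[a,b]$ the scale $N=\ell_a$. Then $x_k/N^k$ has a finite positive limit for $a\le k\le b$, and $x_{b+1}=o(N^{b+1})$. The scale of every later interval is $o(N)$.

Fix a small $\eta>0$. In case (1), apply Lemma \ref{lem:scale} to each interval, and let $y$ be the $f$-vector of the disjoint union of the resulting flag complexes. This union has dimension less than $r$. In case (2), apply Corollary \ref{cor:scale} to each interval, combine the spheres by Lemma \ref{lem:glue}, and let $y$ be the $\gamma$-vector of the result. If $q=0$, use the complex $\{\emptyset\}$ or the octahedral sphere, respectively.

In either case, each $y_k$ with $k\ge1$ is a sum of one contribution from each interval. Suppose that $k$ lies in an interval of scale $N$. Earlier intervals contribute zero, later intervals contribute $o(N^k)$, and the interval itself contributes a number within $3\eta N^k$ of $x_k$. If $\eta$ is small enough, we conclude that eventually $|y_k-x_k|\le\epsilon x_k$ for all $k\le q$. For $k>q$, we have $y_k=0$ while $x_k$ is bounded. Since $C\to\infty$, the late terms of our sequence are not counterexamples. This contradiction proves the theorem. \qed

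\section{Implications for balanced complexes}\label{sec:implications}

Call a subset of $\{1,\dots,s\}\times\{1,2,\dots\}$ \emph{rainbow} if its elements have distinct first coordinates. Its \emph{height} is its largest second coordinate. There are $\binom skm^k$ rainbow $k$-sets of height at most $m$, and any complex of rainbow sets is $s$-colorable.

\begin{proof}[Proof of Theorem \ref{thm:bal}]
By Proposition \ref{prp:good} and Observation \ref{obs:good}, the vector $(\gamma_1,\dots,\gamma_r)$ is positive and $3d$-good. Put $\lambda_k=(\gamma_k/\binom rk)^{1/k}$. Proposition \ref{prp:means} gives $\lambda_{k+1}\le\lambda_k+C$, with $C$ depending only on $d$.

The integers $m_k=\max\{1,\lfloor\lambda_k-kC\rfloor\}$ are therefore weakly decreasing. Take $s=r$, and let the $k$-element faces of $\Gamma$ be the rainbow $k$-sets of height at most $m_k$. This is a balanced complex of dimension $r-1$. We have $|m_k-\lambda_k|=O(1)$, and $\lambda_k$ is bounded away from zero because $\gamma_k\ge1$. Hence
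\[|f_k(\Gamma)-\gamma_k|=\binom rk|m_k^k-\lambda_k^k|=O(\gamma_k^{1-1/k}).\]
Enlarging $C$ completes the proof.
\end{proof}

One extra color is enough to absorb the error.

\begin{proof}[Proof of Corollary \ref{cor:KK}]
Keep the notation above, and take $s=r+1$. For $1\le j\le r$, put
\[\mu_j=\left(\frac{\gamma_j}{\binom{r+1}j}\right)^{1/j}=\Big(1-\frac j{r+1}\Big)^{1/j}\lambda_j.\]
The factor in front of $\lambda_j$ is strictly decreasing in $j$. If $\gamma_k$ is large, then so are $\lambda_1,\dots,\lambda_k$, since $\lambda_{j+1}\le\lambda_j+C$. The same inequality then gives $\mu_{j+1}\le\mu_j-1$, and hence $\lceil\mu_{j+1}\rceil\le\lfloor\mu_j\rfloor$, for $1\le j\le\min\{k,r-1\}$.

For each $1\le j\le\min\{k+1,r\}$, choose exactly $\gamma_j$ rainbow $j$-sets of height at most $\lceil\mu_j\rceil$, including all those of height at most $\lfloor\mu_j\rfloor$. With the empty set, they form an $(r+1)$-colorable simplicial complex whose $f$-vector is $(\gamma_0,\dots,\gamma_{k+1})$. In particular, a pair $(\gamma_k,\gamma_{k+1})$ can violate the Kruskal-Katona inequalities only if both of its entries are less than $N_0$.
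\end{proof}

\begin{example}
The join of $r$ polygons, each with $m+4$ vertices, has $\gamma$-polynomial $(1+mt)^r$, and so do its suspensions. Here $\lambda_1=\dots=\lambda_r=m$. Thus the first inequality of Theorem \ref{thm:bal} is sharp up to the value of $C$, for all $d$ and all $r\le d/2$.
\end{example}

The error term in Theorem \ref{thm:main}(2) cannot be dropped, by the examples of \cite{LN}. On the other hand, Conjecture \ref{conj:NP} would imply a positive answer to the following question.

\begin{prob}
Does the first inequality of Theorem \ref{thm:bal} hold with $C=0$?
\end{prob}

\end{document}
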